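\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\KL}[2]{\mathcal D_{\mathrm{KL}}(#1\,\|\,#2)}
\newcommand{\bd}{\bar d}
\newcommand{\tp}{^{\intercal}}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\mean}{mean}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\artanh}{artanh}

\title{Robust Trickle-Down and the Sharp Mixing Threshold\\ of the Sherrington--Kirkpatrick Model with Arbitrary Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

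\begin{document}
\maketitle

\begin{abstract}
The trickle-down method of Anari, Koehler and Vuong shows that Glauber dynamics for the Sherrington--Kirkpatrick model mixes in $O(n\log n)$ steps, simultaneously for all external fields, up to inverse temperature $\beta\approx0.295$. Later work extended this to $\beta<1/2$. We determine the exact threshold. It is the point $\beta_*$ at which the TAP free energy stops being globally convex, and it satisfies $0.615<\beta_*<0.65$. Below $\beta_*$, approximate tensorization of entropy holds with a dimension-free constant under every field. Above $\beta_*$, some field makes the mixing time exponential. In particular, the recent zero-field mixing results for $\beta<1$ do not extend to all fields. The upper bound comes from a version of trickle-down that only needs an approximate formula for the free energy.
\end{abstract}

\section{Introduction}

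Localization schemes reduce the analysis of a Markov chain to a static question: how large can the covariance matrix of the target measure become under an external field \cite{CE22}? The trickle-down equation of Anari, Koehler and Vuong \cite{AKV24} attacks this question by backward induction from a product measure. Its first application was to the \emph{Sherrington--Kirkpatrick (SK) model}
\[
\nu_{\beta,h}(x)\propto\exp\Big(\frac\beta2\ip x{Wx}+\ip hx\Big),\qquad x\in\{\pm1\}^n.
\]
Here $W$ is a GOE matrix: it is symmetric, with independent entries $W_{ij}\sim\mathcal N(0,(1+\delta_{ij})/n)$ for $i\le j$. They proved $O(n\log n)$ mixing of Glauber dynamics up to $\beta\approx0.295$, improving the range $\beta<1/4$ of \cite{BB19,EKZ22,AJKPV22}. For a typical $W$, their guarantee holds for \emph{all fields $h$ at once}. It therefore also covers conditioning on any set of spins and posteriors under Gaussian observations.

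Wang \cite{Wang26} extended this guarantee to $\beta<1/2$. Boban, Li and Oveis Gharan \cite{BLO26} obtained a spectral gap, and $O(n^2)$ mixing, up to $1/2+5\cdot10^{-5}$. At $h=0$, a spectral gap and cutoff are now known for every $\beta<1$ \cite{OAIa,OAIb}. It is natural to ask whether the guarantee for all fields also reaches $\beta=1$.

\paragraph{Our contribution.} We show that it does not, and we find where it ends.

\begin{theorem}[Informal]
There is a constant $\beta_*\in(0.615,0.65)$ such that, with high probability over $W$, Glauber dynamics mixes in $O(n\log n)$ steps for every external field if $\beta<\beta_*$, and needs $e^{\Omega(n)}$ steps for some external field if $\beta>\beta_*$.
\end{theorem}

\subsection{Our results}

Throughout, ``w.h.p.'' means with probability at least $1-e^{-cn}$ over $W$, for all large $n$. Constants $c,C>0$ depend only on $\beta$.

\paragraph{The convexity threshold.} For $m\in[-1,1]^n$ write $d_i=1-m_i^2$, $D=\diag(d)$ and $\bd=\frac1n\sum_id_i$. The TAP free energy \cite{TAP77} is
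\[
\Gamma_\beta(m)=\sum_i\iota(m_i)-\frac\beta2\ip m{Wm}-\frac{n\beta^2}4\bd^{\,2},\qquad
\iota(t)=\tfrac{1+t}2\log(1+t)+\tfrac{1-t}2\log(1-t).
\]
On $(-1,1)^n$ its gradient is $\artanh m-\beta Wm+\beta^2\bd m$ and its Hessian is
\begin{equation}\label{eq:H}
H_\beta(m)=D^{-1}-\beta W+\beta^2\bd I-\frac{2\beta^2}nmm\tp.
\end{equation}
Let $\kappa_n(\beta)=\inf_{m\in(-1,1)^n}\lambda_{\min}(H_\beta(m))$.

\begin{theorem}\label{thm:threshold}
The limit $\kappa(\beta)=\lim_n\E\kappa_n(\beta)$ exists and is continuous on $[0,1]$. There is $\beta_*\in(0.615,0.65)$ such that $\kappa>0$ on $[0,\beta_*)$ and $\kappa<0$ on $(\beta_*,1]$.
\end{theorem}

\paragraph{Rapid mixing below the threshold.} Approximate tensorization of entropy (ATE) is defined in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:fast}
Let $0<\beta<\beta_*$. W.h.p., the following hold simultaneously for all $h\in\R^n$.
\begin{enumerate}
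\item $\cov(\nu_{\beta,h})\preceq CI$, and $\nu_{\beta,h}$ satisfies ATE with constant $C$.
\item Glauber dynamics for $\nu_{\beta,h}$ has $t_{\rm mix}(\epsilon)\le Cn\log(n/\epsilon)$ for all $\epsilon\in(0,1)$.
\item The TAP equation $m=\tanh(h+\beta Wm-\beta^2\bd m)$ has a unique solution, and it is within Euclidean distance $C$ of $\mean(\nu_{\beta,h})$.
\end{enumerate}
\end{theorem}

\paragraph{Slow mixing above the threshold.}

\begin{theorem}\label{thm:slow}
Let $\beta>\beta_*$. W.h.p., there is $h\in\R^n$ for which Glauber dynamics for $\nu_{\beta,h}$ has $t_{\rm mix}(1/4)\ge e^{cn}$.
\end{theorem}

The field in Theorem~\ref{thm:slow} depends on $W$, so there is no conflict with \cite{OAIa,OAIb}. We do not treat $\beta=\beta_*$, and we do not have a closed form for $\beta_*$.

\subsection{Our techniques}

\paragraph{Challenge: the operator norm forgets the field.} The argument of \cite{AKV24} bounds all covariance matrices along the localization by a single scalar. The TAP approximation $\cov(\nu_{\beta,h})\approx H_\beta(m)^{-1}$ is much finer, but it is hard to justify directly for a field that is allowed to depend on $W$.

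\paragraph{Trickle-down for approximate free energies.} The log-partition function solves a Hamilton--Jacobi equation, whose second derivative in $h$ is the trickle-down equation. We substitute the Legendre transform of $\Gamma_\beta$ into this equation. The residual need not be small. It suffices that it is Lipschitz in $h$: by the Feynman--Kac formula, the error in the free energy is then Lipschitz too, and this already bounds the covariance. The residual is an explicit trace of $H_\beta(m)^{-1}$, so what remains is a question about random matrices.

\paragraph{From nonconvexity to a bottleneck.} A nonconvex free energy need not have two wells, since its minimizers could form a circle. We show that slightly above $\beta_*$, the second smallest eigenvalue of $H_\beta(m)$ is uniformly positive. A lemma in convex geometry then produces a field and a hyperplane with a barrier of order $n$. Larger $\beta$ is handled by freezing a fraction of the spins.

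\subsection{Other related work}

Guo, Spielman and Zhang \cite{GSZ26} prove a spectral gap for every Ising model whose zero-diagonal interaction matrix has $\lambda_{\max}(\tanh J)<1$, with $\tanh$ taken entrywise. For SK this gives $\beta<1/2$. Gufler, Schertzer and Schmidt \cite{GSS22} showed that global convexity of the TAP free energy fails for $\beta>0.798$.

The closest work to our upper bound is that of Davies, Lee, Sandhu and Shi \cite{DLSS26} and Lee, Sandhu and Shi \cite{LSS26}. They sample from the zero-field model by running isotropic stochastic localization with the TAP drift, in the style of \cite{EMS22}, and reweighting by Jarzynski's equality. Our identity \eqref{eq:FK} is the same kind of reweighting. Our Lemma~\ref{lem:residual} is an analogue of their Lipschitz bound on the weights, which they also obtain through chaining for the resolvent. We localize along the interaction matrix, so that every field leads to a product measure, and we compare two initial fields. This gives a covariance bound that is uniform in $h$.

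The existence of $\kappa$ follows the superadditivity argument of Guerra and Toninelli \cite{GT02}. Lemmas~\ref{lem:upper} and~\ref{lem:lower} are a high-temperature form of the TAP representation of Subag \cite{Sub18} and Chen, Panchenko and Subag \cite{CPS23}. We prove the versions we need, using their idea of many replicas, Eldan's decomposition \cite{Eld20} and Talagrand's lower-tail argument \cite{Tal11}.

\subsection{Organization}

Section~\ref{sec:prelim} collects standard facts. Section~\ref{sec:robust} proves the general trickle-down estimate. Sections~\ref{sec:threshold}, \ref{sec:fast} and~\ref{sec:slow} prove Theorems~\ref{thm:threshold}, \ref{thm:fast} and~\ref{thm:slow}. In each of them the supporting lemmas follow the main proof.

\section{Preliminaries}\label{sec:prelim}

We write $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$ for the Euclidean, operator and Frobenius norms. The two smallest eigenvalues of a symmetric matrix are $\lambda_1\le\lambda_2$. The product measure on $\{\pm1\}^n$ with mean $m$ is $\pi_m$. For $m\in(-1,1)^n$,
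\begin{equation}\label{eq:product}
\log\frac{\pi_m(x)}{\pi_0(x)}=\sum_i\iota(m_i)+\ip{\artanh m}{x-m}.
\end{equation}

\paragraph{Gaussian facts.} For symmetric $V$, $\Tr(WV)\sim\mathcal N(0,2\|V\|_F^2/n)$. If $f$ is $L$-Lipschitz in Frobenius norm, then
\[
\P(|f(W)-\E f(W)|>t)\le2e^{-nt^2/(4L^2)},\qquad \Var f(W)\le2L^2/n.
\]
We have $\E\lambda_{\max}(W)\to2$ and $\E\lambda_{\max}(W_{SS})\le2\sqrt{|S|/n}$. In particular $\|W\|\le3$ w.h.p. We use the Sudakov--Fernique inequality with means \cite{Vit00}: if Gaussian processes $X,Y$ have the same mean function and $\E(X_t-X_{t'})^2\le\E(Y_t-Y_{t'})^2$ for all $t,t'$, then $\E\sup X\le\E\sup Y$.

\paragraph{Functional inequalities and mixing.} A step of Glauber dynamics resamples a uniformly chosen spin from its conditional law. Its worst-start mixing time in total variation is $t_{\rm mix}(\epsilon)$. A measure $\nu$ satisfies ATE with constant $C$ if
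\[
\Ent_\nu f\le C\sum_i\E_\nu\Ent_{\nu(\cdot\mid x_{\sim i})}f\qquad\text{for all }f\ge0.
\]
Each Glauber step then contracts $\KL\cdot\nu$ by the factor $1-1/(Cn)$. The next statement combines \cite[Proposition 39 and Lemma 40]{CE22} with the supermartingale lemma of \cite{AKV24}, as in Section 4.1 of the latter.

\begin{proposition}\label{prop:ate}
Let $J\succ0$. Suppose that for all $t\in[0,1]$, every Ising model with interaction matrix $tJ$ and arbitrary field has covariance at most $KI$. Then every Ising model with interaction matrix $J$ satisfies ATE with constant $e^{K\|J\|}$.
\end{proposition}

An \emph{$\epsilon$-bottleneck} for $\nu$ is a partition $A_-,A_0,A_+$ of the cube such that $A_\pm$ are nonempty, no single flip leads from $A_-$ to $A_+$, and $\nu(A_0)\le\epsilon\min_\pm\nu(A_\pm)$. The lighter of $A_\pm$ then has conductance at most $\epsilon$, so $t_{\rm mix}(1/4)\ge1/(4\epsilon)$ \cite[Chapter 7]{LP17}.

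\paragraph{Stochastic localization.} For $X\sim\nu$ on $\{\pm1\}^n$ and an independent Brownian motion $B_t$, let $\nu_t$ be the law of $X$ given $tX+B_t$. Then $\E\nu_t=\nu$. The trace of the trickle-down equation \cite{Eld20,AKV24} and the capacity of the Gaussian channel give, respectively,
\begin{equation}\label{eq:sl}
\int_0^\infty\E\|\cov(\nu_t)\|_F^2\,dt\le n,\qquad \E\,\KL{\nu_t}{\pi_0}\le\KL\nu{\pi_0}+\frac{nt}2.
\end{equation}

\section{Robust trickle-down}\label{sec:robust}

Let $\mu$ be a compactly supported probability measure on $\R^n$ and let $Q\succeq0$. Define
\[
F_s(h)=\log\int e^{\frac s2\ip x{Qx}+\ip hx}\,d\mu(x),
\]
and let $\mu_{s,h}$ be the corresponding Gibbs measure. For a smooth function $\Phi_s(h)$, define its \emph{residual}
\[
R_s=\tfrac12\Tr(Q\nabla^2\Phi_s)+\tfrac12\ip{\nabla\Phi_s}{Q\nabla\Phi_s}-\partial_s\Phi_s.
\]
The residual of $F$ is zero, because $\partial_sF_s(h)=\frac12\E_{\mu_{s,h}}\ip x{Qx}$.

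\begin{theorem}\label{thm:robust}
Let $\Phi$ be smooth on $[0,T]\times\R^n$ with $\Phi_0=F_0$, and suppose $F-\Phi$ and $R$ are bounded. Suppose that for every $s$, $\|\nabla^2\Phi_s\|\le K$ everywhere and $R_s$ is $L$-Lipschitz. Put $\Lambda=LTe^{KT\|Q\|}$. Then for all $s\in[0,T]$ and $h\in\R^n$,
\[
|\mean(\mu_{s,h})-\nabla\Phi_s(h)|\le\Lambda,\qquad \cov(\mu_{s,h})\preceq4(\Lambda+\sqrt K)^2I.
\]
\end{theorem}

The bounds on $F-\Phi$ and $R$ may depend on $n$, since they do not enter the conclusion.

\begin{proof}
The function $e^F$ solves $\partial_se^F=\frac12\Tr(Q\nabla^2e^F)$. Hence $U=e^{F-\Phi}$ solves
\[
\partial_sU=\tfrac12\Tr(Q\nabla^2U)+\ip{Q\nabla\Phi}{\nabla U}+RU,\qquad U_0=1.
\]
Fix $s$, and let $dh_t=Q\nabla\Phi_{s-t}(h_t)\,dt+Q^{1/2}dB_t$ with $h_0=h$. By It\^o's formula, $U_{s-t}(h_t)\exp\int_0^tR_{s-r}(h_r)\,dr$ is a bounded local martingale. Therefore
\begin{equation}\label{eq:FK}
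F_s(h)-\Phi_s(h)=\log\E\exp\int_0^sR_{s-t}(h_t)\,dt.
\end{equation}
Start a second copy at $h'$ and drive it by the same Brownian motion. Gr\"onwall's inequality gives $|h_t-h_t'|\le e^{KT\|Q\|}|h-h'|$. The two integrals in \eqref{eq:FK} thus differ by at most $\Lambda|h-h'|$ on every path. So $F_s-\Phi_s$ is $\Lambda$-Lipschitz, which is the first claim.

For a unit vector $u$ and $x\sim\mu_{s,h}$, let $\xi=\ip u{x-\nabla\Phi_s(h)}$. Then
\[
\log\E e^{t\xi}=F_s(h+tu)-F_s(h)-t\ip u{\nabla\Phi_s(h)}\le\Lambda|t|+Kt^2/2.
\]
At $t=\pm(\Lambda+\sqrt K)^{-1}$ the right side is at most $1$. Hence $1+t^2\E\xi^2/2\le\E\cosh(t\xi)\le e$, and $\Var\xi\le4/t^2$.
\end{proof}

\section{The convexity threshold of the TAP free energy}\label{sec:threshold}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
The limit exists by Lemma~\ref{lem:limit}. It is continuous because $\|H_\beta(m)-H_s(m)\|\le(\|W\|+4)|\beta-s|$. For $0\le s<\beta\le1$,
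\begin{equation}\label{eq:mono}
H_s(m)-\frac s\beta H_\beta(m)=\Big(1-\frac s\beta\Big)\Big[D^{-1}-s\beta\bd I+\frac{2s\beta}nmm\tp\Big]\succeq\Big(1-\frac s\beta\Big)(1-s\beta)I.
\end{equation}
So $\kappa(\beta)\ge0$ implies $\kappa(s)>0$ for all $s<\beta$. By Lemma~\ref{lem:numbers}, $\kappa$ has a zero $\beta_*\in(0.615,0.65)$, and the sign pattern follows.
\end{proof}

The function $\kappa_n(\beta)$ is $1$-Lipschitz in $W$, so w.h.p.\ it is within any fixed tolerance of $\kappa(\beta)$.

\subsection{Existence of the limit}

\begin{lemma}\label{lem:limit}
For $\beta\in[0,1]$, the limit $\kappa(\beta)$ exists. If $\kappa(\beta)<0$, then w.h.p.\ there are $x,y\in[-1+c,1-c]^n$ with
\[
\Gamma_\beta(y)\le\Gamma_\beta(x)+\ip{\nabla\Gamma_\beta(x)}{y-x}-cn.
\]
\end{lemma}

\begin{proof}
For $r\in[-1,1]$ let
\[
M_n(r)=\sup_{|z|^2=n,\ m\in(-1,1)^n}\Big\{\beta\ip z{Wz}-\sum_i\Big(\frac{z_i^2}{d_i}+\beta^2d_i-4\beta^2rm_iz_i+2\beta^2r^2\Big)\Big\}.
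\]
The maximum of the expression in braces over $r$ is $-\ip z{H_\beta(m)z}$. Hence $-n\kappa_n=\sup_rM_n(r)$. The function $M_n(r)/n$ is $8$-Lipschitz in $r$, is $1$-Lipschitz in $W$, and is at most $\|W\|+4$ in absolute value. So $-\E\kappa_n=\sup_r\E M_n(r)/n+o(1)$.

Split the coordinates into blocks of sizes $n_j$, and restrict $z$ to the set where $|z^{(j)}|^2=n_j$ for every $j$. On this set, compare $\ip z{Wz}$ with $\sum_j\ip{z^{(j)}}{W^{(j)}z^{(j)}}$, where the $W^{(j)}$ are independent GOE matrices of size $n_j$. The variances agree, and the covariances satisfy
\[
\frac2n\ip z{z'}^2\le\sum_j\frac2{n_j}\ip{z^{(j)}}{z'^{(j)}}^2.
\]
By Sudakov--Fernique, the expected restricted supremum is at least $\sum_j\E M_{n_j}(r)$. Fekete's lemma gives $\E M_n(r)/n\to\sup_N\E M_N(r)/N$, and the convergence is uniform in $r$ by the Lipschitz bound. Thus $\kappa(\beta)=-\sup_{r,N}\E M_N(r)/N$.

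If $\kappa(\beta)<0$, choose $r,N$ with $\E M_N(r)>0$. By monotone convergence this stays true with $m$ restricted to $\|m\|_\infty\le1-\epsilon$, for some $\epsilon>0$. Apply the comparison above, with this restriction, to blocks of size $N$ and one smaller leftover block. By concentration, there is $\gamma>0$ such that w.h.p.\ some $z,m$ satisfy
\[
|z|^2=n,\qquad\|z\|_\infty\le\sqrt N,\qquad\|m\|_\infty\le1-\epsilon,\qquad\ip z{H_\beta(m)z}\le-2\gamma n.
\]
For $|t|\le\epsilon/(2\sqrt N)$, the derivative of $\ip z{H_\beta(m+tz)z}$ in $t$ is $O_{N,\epsilon}(n)$. So this form stays below $-\gamma n$ for $0\le t\le t_0$, where $t_0$ is a constant. Take $x=m$ and $y=m+t_0z$.
\end{proof}

\subsection{Numerical bounds}

\begin{lemma}\label{lem:numbers}
$\kappa(0.615)>0$ and $\kappa(0.65)<0$.
\end{lemma}

\begin{proof}
Let $g,g_1,\dots,g_n$ be independent standard Gaussians.

\emph{The bound at $\beta=0.65$.} We freeze the spins on which the top eigenvector is small. Let $v$ be a top unit eigenvector of $W$ with a random sign. It is uniform on the sphere and independent of the spectrum. Put $S=\{i:\sqrt n|v_i|>0.6\}$ and $u=v_S/|v_S|$. Take $m_i=0$ on $S$ and let $m_i\to1$ off $S$. This gives
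\[
\kappa_n\le1+\beta^2|S|/n-\beta\ip u{Wu}.
\]
Given $v$ and the spectrum, the law of $W$ is invariant under rotations of $v^\perp$. So the conditional mean of $\ip u{Wu}$ is $|v_S|^2\lambda_{\max}+(1-|v_S|^2)(\Tr W-\lambda_{\max})/(n-1)$. Therefore
\[
\kappa(\beta)\le1+\beta^2\,\P(|g|>0.6)-2\beta\,\E[g^2;|g|>0.6]<1+0.5486\beta^2-1.8966\beta<0.
\]

\emph{The bound at $\beta=0.615$.} For $|z|^2=|z'|^2=n$ and $\rho=\ip z{z'}/n$, the processes $\ip z{Wz}$ and $2\sum_ig_iz_i$ have squared increments $4n(1-\rho^2)\le8n(1-\rho)$. By Sudakov--Fernique,
\begin{equation}\label{eq:SF}
-\E\kappa_n\le\E\sup_{|z|^2=n,\,m}\Big\{\frac1n\sum_i\Big(2\beta g_iz_i-\frac{z_i^2}{d_i}-\beta^2d_i\Big)+2\beta^2\Big(\frac{\ip mz}n\Big)^2\Big\}.
\end{equation}
Let $t=3/4$. Define $w(g)$ to be $25/16$ for $|g|\le3/5$, $7/16$ for $3/5<|g|\le1$, and $175/256$ for $|g|>1$. Then $\E[1/w(g)]<1.29$, so $2\beta^2\E[1/w(g)]<1$. Outside an event contributing $o(1)$ to \eqref{eq:SF}, Cauchy--Schwarz therefore bounds the last term by $\frac1n\sum_iw(g_i)(1-d_i)z_i^2$. Since $|z|^2=n$, the expression in braces is then at most
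\[
t^2-1+\frac1n\sum_i\big(2\beta g_iz_i-A_iz_i^2-\beta^2d_i\big),\qquad A_i=t^2+(1-d_i)\big(1/d_i-w(g_i)\big).
\]
Dropping the index, we claim that $A>0$ and $g^2/A-d\le(g^2/t^2-1)_+$ for all $d\in(0,1]$.
\begin{itemize}
\item If $|g|\le3/5$, then $dA=\frac9{25}+(\frac54d-\frac45)^2\ge g^2$.
\item If $3/5<|g|\le t$, then $dA=t^2+\frac7{16}(1-d)^2\ge g^2$.
\item If $|g|>t$, then $w\le1-t^4/g^2$. Hence $A\ge t^2$ and
\[
g^2(1/d-w)-t^2A=(g^2-t^2)(1/d-w)+t^2(1-wd)-t^4\ge g^2(1-w)-t^4\ge0.
\]
So $g^2/t^2-g^2/A=g^2(1-d)(1/d-w)/(t^2A)\ge1-d$.
\end{itemize}
Maximizing over each $z_i$ separately and using the claim,
\[
\kappa(\beta)\ge1-t^2-\beta^2\,\E(g^2/t^2-1)_+>0.4375-1.1556\beta^2>0.\qedhere
\]
\end{proof}

\section{Rapid mixing below the threshold}\label{sec:fast}

Fix $0<\beta<\beta_*$, and put $Q=W+4I$ and $\kappa_0=\min\{\kappa(\beta)/2,1-\beta^2\}$. Let $\G$ be the set of symmetric matrices $W$ such that
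\[
\|W\|\le3\qquad\text{and}\qquad H_s(m)\succeq\kappa_0I\quad\text{for all }s\in[0,\beta],\ m\in(-1,1)^n.
\]
This set is closed and convex. By \eqref{eq:mono} and the concentration of $\kappa_n(\beta)$, we have $W\in\G$ w.h.p.

\subsection{Covariance bound and approximate tensorization}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Assume that $W\in\G$ and that the conclusion of Lemma~\ref{lem:residual} holds. We apply Theorem~\ref{thm:robust} with $\mu=\pi_0$ and $T=\beta$, so that $\mu_{s,h}=\nu_{s,h}$, and with
\[
\Phi_s(h)=2ns+\max_{m\in[-1,1]^n}\{\ip hm-\Gamma_s(m)\}.
\]
The function $\Gamma_s$ is strongly convex, and $\iota'$ blows up at $\pm1$. So the maximizer $m=m_s(h)$ is interior and is the unique solution of $\nabla\Gamma_s(m)=h$, which is the TAP equation. It is smooth in $(s,h)$ by the implicit function theorem, and
\[
\nabla\Phi_s=m,\qquad\nabla^2\Phi_s=H_s(m)^{-1},\qquad\partial_s\Phi_s=2n+\tfrac12\ip m{Wm}+\tfrac12ns\bd^{\,2}.
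\]
Thus $K=1/\kappa_0$ works, and $m_s$ is $K$-Lipschitz in $h$. Also $\Phi_0=\sum_i\log\cosh h_i=F_0$, and both $\Phi_s$ and $F_s$ stay within $O(n)$ of $F_0$. Since $|m|^2=n-n\bd$, the residual is
\[
2R_s(h)=\Tr(QH_s(m)^{-1})-ns\bd^{\,2}-4n\bd.
\]
It is bounded, and it is $C$-Lipschitz in $h$ by Lemma~\ref{lem:residual}. Theorem~\ref{thm:robust} gives item 3, and it gives $\cov(\nu_{s,h})\preceq CI$ for all $s\le\beta$ and all $h$. Proposition~\ref{prop:ate} with $J=\beta Q$ completes item 1.

For item 2 we need a warm start that does not depend on $h$. In $\lceil n\log(2n/\epsilon)\rceil$ steps, every site is selected with probability at least $1-\epsilon/2$. Condition on such a sequence of sites, and let $\rho$ be the resulting law. Let $\pi=\pi_{\tanh h}$. Since $\beta\sum_j|W_{ij}|\le3\sqrt n$, an update of site $i$ produces a given spin with probability at most $e^{6\sqrt n}$ times its probability under $\pi$. Looking at the last update of each site gives $\rho\le e^{6n^{3/2}}\pi$. Also $\pi\le e^{3n}\nu_{\beta,h}$. Hence $\KL\rho{\nu_{\beta,h}}\le9n^{3/2}$. By ATE and Pinsker's inequality, $O(n\log(n/\epsilon))$ further steps bring $\rho$ within total variation distance $\epsilon/2$ of $\nu_{\beta,h}$.
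\end{proof}

\subsection{The residual is Lipschitz}

\begin{lemma}\label{lem:residual}
W.h.p., for every $s\in[0,\beta]$ the function $m\mapsto\Tr(QH_s(m)^{-1})-ns\bd^{\,2}-4n\bd$ is $C$-Lipschitz on $(-1,1)^n$.
\end{lemma}

\begin{proof}
For $(s,d,W)$ in the convex set $[0,\beta]\times(0,1]^n\times\G$, let $B=s^2\bd I-sW$ and define
\[
G=(D^{-1}+B)^{-1},\qquad P=(I+BD)^{-1},\qquad\Delta(s,d,W)=\Tr(QG)-ns\bd^{\,2}-4n\bd.
\]
We have $D^{-1}+B\succeq H_s(m)\succeq\kappa_0I$. So $G=DP$ and $P=I-BG$ have operator norm at most $C$.

\emph{Step 1: the rank-one term.} Write $H=H_s(m)$. By the resolvent identity,
\[
\Tr(QH^{-1})-\Tr(QG)=\frac{2s^2}n\ip m{GQH^{-1}m}.
\]
The derivative of $D^{-1}$ in $m$ along $v$ is $2D^{-1}\diag(m_iv_i)D^{-1}$. The matrices $D^{-1}G=P$ and $D^{-1}H^{-1}=I-(H-D^{-1})H^{-1}$ are bounded. So the derivatives of $G$ and $H^{-1}$ along $v$ have operator norm at most $C|v|$. As $|m|^2\le n$, the displayed difference is $C$-Lipschitz in $m$. The map $m\mapsto d$ is $2$-Lipschitz, so it remains to show that $\sup_{s,d}|\nabla_d\Delta|\le C$ w.h.p.

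\emph{Step 2: deterministic bounds.} For $e\in\R^n$ let $\bar e=\frac1n\sum_ie_i$. The derivative of $\Delta$ in $d$ along $e$ is
\[
X_{s,d,e}(W)=\Tr\big(\diag(e)\,PQP\tp\big)-\Tr\big(\bar eI\,[s^2GQG+(2s\bd+4)I]\big).
\]
Both $\diag(e)$ and $\bar eI$ have Frobenius norm at most $|e|$. In any variable, $\partial P=-P\,\partial(BD)\,P$. So the derivative of $X$ along $e'$ in $d$, or along $V$ in $W$, is a sum of $O(1)$ traces of products of bounded length. Each product has one factor $\diag(e)$ or $\bar eI$, and one factor $\diag(e')$, $\bar e'I$ or $V$. Its other factors are among $s,\bd,D,W,P,P\tp$. These are bounded, and they are Lipschitz in operator norm with respect to $|s-s'|+\|d-d'\|_\infty$. Bounding the first two factors in Frobenius norm and the rest in operator norm gives:
\begin{enumerate}
\item[(a)] $\|\nabla_d^2\Delta\|\le C$.
\item[(b)] Let $\theta=(s,d,e)$ and $\theta'=(s',d',e')$ with $|e|,|e'|\le1$, and put $\varrho(\theta,\theta')=|s-s'|+\|d-d'\|_\infty+|e-e'|$. On $\G$, the function $X_\theta$ is $C$-Lipschitz in $W$, and $X_\theta-X_{\theta'}$ is $C\varrho(\theta,\theta')$-Lipschitz in $W$.
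\end{enumerate}
From now on, all functions are evaluated at the Frobenius projection $\widetilde W$ of $W$ onto $\G$. The projection is $1$-Lipschitz, so (b) holds for all $W$. Moreover $\widetilde W=W$ w.h.p.

\emph{Step 3: the mean.} Fix $s$ and $d$, and let $\tau=\frac1n\Tr G$. On the interior of $\G$, the derivative of $G$ along $V$ is $sGVG$. Elsewhere it is bounded by $C\|V\|_F$ almost everywhere. Gaussian integration by parts gives, entrywise,
\begin{equation}\label{eq:ibp}
\E[\widetilde WG]=s\,\E[\tau G+G^2/n]+O(e^{-cn}).
\end{equation}
The function $\tau$ is $C/\sqrt n$-Lipschitz in $W$, so $\Var\tau\le C/n^2$. Let $\epsilon(s)=\E\tau-\bd$. Inserting \eqref{eq:ibp} into $G=D-s^2\bd DG+sD\widetilde WG$ gives
\[
\E G_{ii}=d_i+s^2d_i\,\epsilon\,\E G_{ii}+O(1/n).
\]
Since $0\le G_{ii}\le C$, this implies $\E G_{ii}\le1+C|\epsilon|+C/n$. Averaging the identity over $i$ then gives
\[
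|\epsilon|\le\beta^2|\epsilon|(1+C|\epsilon|)+C/n.
\]
Now $\beta<1$, $\epsilon(0)=0$, and $\epsilon$ is continuous in $s$. Hence $\epsilon(s)=O(1/n)$ on $[0,\beta]$, uniformly in $d$. So $\E\Tr G=n\bd+O(1)$, and \eqref{eq:ibp} gives $\E\Tr(\widetilde WG)=ns\bd^{\,2}+O(1)$. Thus $|\E\Delta|\le C$ for all $s$ and $d$.

Any $e$ with $|e|\le1$ can be written as $e^1-e^2$, where $|e^j|\le1$ and $d+e^j/4\in(0,1]^n$. Indeed, split the coordinates according to whether $e_i$ points from $d_i$ towards $1/2$. Taylor's formula for $\E\Delta$ between $d$ and $d+e^j/4$, together with (a), gives $|\E X_\theta|\le C$.

\emph{Step 4: chaining.} By (b), the process $X_\theta-\E X_\theta$ has subgaussian increments for the metric $C\varrho/\sqrt n$. It vanishes at $e=0$. The index set has $\varrho$-diameter at most $4$, and it is covered by $(C/t)^{2n+1}$ balls of radius $t$. Dudley's inequality gives
\[
\E\sup_\theta|X_\theta-\E X_\theta|\le\frac C{\sqrt n}\int_0^4\sqrt{(2n+1)\log(C/t)}\,dt=O(1).
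\]
This supremum is $C$-Lipschitz in $W$, so it is $O(1)$ w.h.p. With Step 3, $\sup_{s,d}|\nabla_d\Delta|=\sup_\theta|X_\theta|\le C$ w.h.p.
\end{proof}

\section{Slow mixing above the threshold}\label{sec:slow}

Let $\Omega=(-1+1/n,1-1/n)^n$. When $\|W\|\le3$ and $\beta\le1$, we have $|\nabla\Gamma_\beta|\le C\sqrt n\log n$ on $\Omega$. For $A\subseteq\{\pm1\}^n$ put
\[
Z_h(A)=\sum_{x\in A}\pi_0(x)e^{\frac\beta2\ip x{Wx}+\ip hx},\qquad\phi_h(m)=\ip hm-\Gamma_\beta(m).
\]

\subsection{Construction of the bottleneck}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Let $c_0$ be the absolute constant of Lemma~\ref{lem:second}, and let $\delta=\min\{1,c_0\}/2000$.

First suppose that $\beta\in(\beta_*,1)$ is so close to $\beta_*$ that $\kappa(\beta)>-\delta/2$. Then w.h.p.\ $\lambda_1(H_\beta(m))\ge-\delta$ and $\lambda_2(H_\beta(m))\ge1000\delta$ for all $m$. By Lemma~\ref{lem:limit}, the quantity $\theta$ in Lemma~\ref{lem:barrier} is at least $c\sqrt n$ for $f=\Gamma_\beta$ on $\Omega$. Take $a,b,p,u$ and $\eta\ge cn$ from that lemma, and set $h=\nabla\Gamma_\beta(p)$. Then $|h|\le C\sqrt n\log n$, and
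\[
\phi_h(a)=\phi_h(b)=\phi_h(p)+\eta,\qquad\phi_h\le\phi_h(p)+\eta/2\ \text{ on }\Omega\cap(p+u^\perp).
\]
The points $a$ and $b$ lie on opposite sides of the hyperplane $p+u^\perp$, at distance at least $c\sqrt n$ from it. Let
\[
A_\pm=\{x:\pm\ip u{x-p}>2\},\qquad A_0=\{x:|\ip u{x-p}|\le2\}.
\]
No single flip leads from $A_-$ to $A_+$. Lemma~\ref{lem:lower}, applied at $a$ and at $b$, gives $\log Z_h(A_\pm)\ge\phi_h(p)+\eta-n^{0.9}$.

Now let $m\in\conv A_0$. Replacing $m$ by $(1-2/n)m\in\Omega$ changes $\phi_h$ by $O(\log n)$ and leaves the point within distance $3$ of the hyperplane. Next move it along a segment towards whichever of $a,b$ is on the other side. It meets the hyperplane after distance $O(1)$, and $\phi_h$ changes by $O(\sqrt n\log n)$. Lemma~\ref{lem:upper} therefore gives $\log Z_h(A_0)\le\phi_h(p)+\eta/2+2n^{0.9}$. So $\nu_{\beta,h}$ has an $e^{-\eta/3}$-bottleneck.

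For general $\beta>\beta_*$, choose $\beta'\in(\beta_*,\beta)$ to which the first case applies. Let $S$ be the first $n'=\lfloor n(\beta'/\beta)^2\rfloor$ sites. Then $\beta W_{SS}=(\beta'+O(1/n))W'$, where $W'$ is a GOE matrix of size $n'$. W.h.p.\ the $O(1/n)$ term changes Gibbs weights by a bounded factor. So the model on $S$ with interaction $\beta W_{SS}$ has an $e^{-cn}$-bottleneck for some field $h'$. Put $h_S=h'-\beta W_{SS^c}\mathbf 1$ and $h_{S^c}=L\mathbf 1$. As $L\to\infty$, the marginal of $\nu_{\beta,h}$ on $S$ converges to that model. For large finite $L$, the same partition, read on the coordinates in $S$, is a $2e^{-cn}$-bottleneck.
\end{proof}

\subsection{Only one direction is soft}

\begin{lemma}\label{lem:second}
There is an absolute constant $c_0>0$ such that for $\beta\in[1/2,1]$, w.h.p.,
\[
\lambda_2(H_\beta(m))\ge\min\{1/2,\ \kappa_n(\beta)+c_0\}\qquad\text{for all }m\in(-1,1)^n.
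\]
\end{lemma}

\begin{proof}
By concentration and a union bound over $S$, there is an absolute constant $\alpha>0$ such that w.h.p.\ $\|W_{SS}\|\le1/4$ whenever $|S|\le40\alpha n$. Assume this and $\|W\|\le3$.

Suppose $\bd<\alpha$. The set $S=\{i:d_i\ge1/40\}$ then has size at most $40\alpha n$. For every unit vector $u$,
\[
\ip u{(D^{-1}-\beta W)u}\ge\tfrac34|u_S|^2-6|u_S||u_{S^c}|+37|u_{S^c}|^2\ge\tfrac12.
\]
The last term of \eqref{eq:H} has rank one, so $\lambda_2(H_\beta(m))\ge1/2$ by interlacing.

Suppose $\bd\ge\alpha$. Let $u^1,u^2$ be orthonormal eigenvectors for $\lambda_1,\lambda_2$. For a uniform angle $\omega$, let $z=\sqrt n(u^1\cos\omega+u^2\sin\omega)$. Then $\ip z{H_\beta(m)z}\le n\lambda_2$. We lower this form by changing $m$. Let $T=\{i:|z_i|\le\beta d_i/2\}$. Put $d_i'=d_i/2$ on $T$ and $d_i'=d_i$ off $T$. Let $m_i'=\pm\sqrt{1-d_i'}$ have the sign of $z_i$. Then $\ip{m'}z\ge|\ip mz|$. For $i\in T$, the quantity $z_i^2/d_i+\beta^2d_i$ decreases by $\beta^2d_i/2-z_i^2/d_i\ge\beta^2d_i/4$. Hence
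\[
\kappa_n\le\frac1n\ip z{H_\beta(m')z}\le\lambda_2-\frac{\beta^2}{4n}\sum_{i\in T}d_i.
\]
Write $z_i=r_i\cos(\omega-\omega_i)$, where $\sum_ir_i^2=2n$. At least $\alpha n/4$ indices have both $d_i\ge\alpha/2$ and $r_i^2\le8/\alpha$. Each of them lies in $T$ whenever $|\cos(\omega-\omega_i)|\le(\alpha/8)^{3/2}$. Averaging over $\omega$ gives $\kappa_n\le\lambda_2-c_0$.
\end{proof}

\subsection{A separating hyperplane}

\begin{lemma}\label{lem:barrier}
Let $\Omega$ be bounded, open and convex, and let $\delta>0$. Let $f\in C^2(\Omega)$ satisfy $\lambda_1(\nabla^2f)\ge-\delta$ and $\lambda_2(\nabla^2f)\ge1000\delta$ everywhere. Suppose
\[
\theta:=\sup_{x\ne y}\frac{f(x)+\ip{\nabla f(x)}{y-x}-f(y)}{|y-x|}>0.
\]
Then there are $a,b,p\in\Omega$, a unit vector $u$, and $\eta\ge\theta^2/(8\delta)$ with the following properties. Both $\ip u{p-a}$ and $\ip u{b-p}$ are at least $\theta/(2\delta)$. The function $g(x)=f(x)-f(p)-\ip{\nabla f(p)}{x-p}$ satisfies $g(a)=g(b)=-\eta$, and $g\ge-\eta/2$ on $\Omega\cap(p+u^\perp)$.
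\end{lemma}

\begin{proof}
The supremum is finite because $\nabla^2f\succeq-\delta I$. Choose a pair $(x,y)=(a,b)$ whose ratio $\theta_0$ is at least $\theta/2$. Put $\ell=|b-a|$, $u=(b-a)/\ell$ and $r=\theta_0/\delta$. The function
\[
\chi(t)=f(a+tu)-f(a)-t\ip{\nabla f(a)}u+\theta_0t
\]
satisfies $\chi(0)=\chi(\ell)=0$, $\chi'(0)=\delta r$ and $\chi''\ge-\delta$. Hence $\ell\ge2r$, and $\eta:=\max_{[0,\ell]}\chi\ge\delta r^2/2\ge\theta^2/(8\delta)$. Let $t_0$ be a maximizer and $p=a+t_0u$. Since $\chi(t)\ge\eta-\delta(t-t_0)^2/2$, both $t_0$ and $\ell-t_0$ are at least $r$. Also $g(a+tu)=\chi(t)-\eta$. So $g(a)=g(b)=-\eta$, and $g\le0$ on the segment $[a,b]$.

Suppose that $g(p+tv)<-\eta/2$ for some unit vector $v\perp u$ and some $t>0$. The definition of $\theta$ is unchanged if $f$ is replaced by $g$, so $g(p+tv)\ge-\theta t$. Hence $t>\eta/(2\theta)\ge r/8$. Let $s=r/8$, $x=p+sv$ and $\sigma=\ip{\nabla g(x)}v$. The definition of $\theta$ at $x$, with $y=p$ and with $y=p+tv$, gives
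\[
g(x)\le s(\theta+\sigma)\qquad\text{and}\qquad g(x)\le(t-s)(\theta-\sigma).
\]
Use the first bound if $\sigma\le\theta$ and the second otherwise. In both cases $g(x)\le2\theta s\le32\delta s^2$.

The function $\tilde g=g+\frac\delta2|\cdot-p|^2$ is convex. It is nonnegative, since it vanishes with its gradient at $p$. It is at most $33\delta s^2$ at $p-su$, $p+su$ and $p+sv$, and hence on the triangle they span. This triangle contains a disc of radius $0.4s$. In its plane, the Laplacian of $\tilde g$ is at least $\lambda_1+\lambda_2+2\delta\ge1000\delta$. So the average of $\tilde g$ over the boundary of the disc is at least $1000\delta(0.4s)^2/4=40\delta s^2$. This is a contradiction.
\end{proof}

\subsection{TAP bounds that are uniform in the field}

\begin{lemma}\label{lem:upper}
Let $\beta\le1$. W.h.p., for all $h$ and all nonempty $A\subseteq\{\pm1\}^n$,
\[
\log Z_h(A)\le\max_{\conv A}\phi_h+n^{0.9}.
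\]
\end{lemma}

\begin{proof}
Let $k=\lceil n^{1/4}\rceil$. For $w$ in the grid $(\frac1n\mathbb Z\cap[-1,1])^n$ and $x^1,\dots,x^k$ in the cube, put $\Sigma=\sum_j(x^j-w)(x^j-w)\tp$ and
\[
V=\frac\beta2\Tr(W\Sigma)-\frac{\beta^2}{4n}\|\Sigma\|_F^2.
\]
Then $\E_We^V=1$. By Markov's inequality and a union bound, w.h.p.\ $\log\E_{\pi_w^{\otimes k}}e^V\le2n\log n$ for every grid point $w$. Assume this and $\|W\|\le3$.

Let $\nu$ be any measure on the cube, with mean $m$ and covariance $\Xi$. Round $m$ towards zero to a grid point $w$. Then $|m-w|^2\le1/n$, and $\pi_m\le(1+1/n)^n\pi_w$. For $x\sim\nu$ let $y=x-w$ and $M=\E yy\tp=\Xi+(m-w)(m-w)\tp$. The Gibbs variational principle, tested on $\nu^{\otimes k}$ and divided by $k$, gives
\[
\frac\beta2\Tr(WM)-\frac{\beta^2}{4n}\Big(\E|y|^4+k\|M\|_F^2\Big)-\KL\nu{\pi_w}\le\frac{2n\log n}k.
\]
We have $\E|y|^2=n\bd+|m-w|^2$ and $\Var|y|^2=4\ip w{\Xi w}\le4n\|\Xi\|_F$. Since $\log(\pi_w/\pi_0)$ is affine on the support of $\pi_w$,
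\[
\KL\nu{\pi_w}=\KL\nu{\pi_0}-\sum_i\iota(m_i)+\KL{\pi_m}{\pi_w},
\]
and the last term is at most $1$. Finally, $\E_\nu\ip x{Wx}=\ip m{Wm}+\Tr(W\Xi)$. Together these give
\begin{equation}\label{eq:pure}
\frac\beta2\E_\nu\ip x{Wx}-\KL\nu{\pi_0}\le-\Gamma_\beta(m)+O\Big(n^{3/4}\log n+\|\Xi\|_F+n^{-3/4}\|\Xi\|_F^2\Big).
\end{equation}

Now let $\nu=\nu_{\beta,h}(\cdot\mid A)$, so that $\log Z_h(A)=\E_\nu[\frac\beta2\ip x{Wx}+\ip hx]-\KL\nu{\pi_0}$. By \eqref{eq:sl}, some $t\le n^{-1/2}$ has $\E\|\cov(\nu_t)\|_F^2\le n^{3/2}$. Replacing $\nu$ by $\nu_t$ in the last expression lowers it by at most $\sqrt n/2$ on average. The mean of $\nu_t$ lies in $\conv A$. Apply \eqref{eq:pure} to $\nu_t$ and take expectations.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $\beta<1$. W.h.p., for all $m\in\Omega$, all $|h|\le n^{0.6}$ and all unit vectors $u$,
\[
\log Z_h\big(\{x:|\ip u{x-m}|\le n^{0.2}\}\big)\ge\phi_h(m)-n^{0.9}.
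\]
\end{lemma}

\begin{proof}
First fix $m\in\Omega$ and unit vectors $u,v$. Write $y=x-m$, and let $B$ be the set of $x$ with
\[
|\ip uy|\le n^{0.1},\qquad|\ip vy|\le n^{0.1},\qquad\big||y|^2-n\bd\big|\le n^{0.6}.
\]
By Chebyshev's inequality, $\pi_m(B)\ge1/2$. Define
\[
Y(W)=\E_{\pi_m}\Big[\mathbf 1_B\exp\Big(\frac\beta2\ip y{Wy}-\frac{\beta^2}{4n}|y|^4\Big)\Big].
\]
Then $\E Y\ge1/2$. With $x,x'$ independent from $\pi_m$,
\[
\E\Big[Y^2+\frac1n\|\nabla Y\|_F^2\Big]\le\E\Big[\mathbf 1_B(x')\Big(1+\frac{\ip y{y'}^2}n\Big)e^{\beta^2\ip y{y'}^2/(2n)}\Big]\le C.
\]
The last bound holds because $\beta<1$ and because, given $x'\in B$, Hoeffding's lemma makes $\ip y{y'}$ subgaussian with variance proxy $|y'|^2\le n+n^{0.6}$. By the Paley--Zygmund and Markov inequalities, the set
\[
\mathcal A=\{W:Y\ge1/4,\ \|\nabla\log Y\|_F\le C\sqrt n\}
\]
has probability at least $c$, for a suitable $C$. By concentration, $W$ is within Frobenius distance $n^{0.1}$ of $\mathcal A$ with probability $1-e^{-cn^{1.2}}$. In that case, convexity of $\log Y$ gives $\log Y(W)\ge-Cn^{0.6}$. A union bound makes this hold w.h.p.\ for all $m,u,v$ in $n^{-2}$-nets of $\Omega$ and of the sphere, which have size $e^{O(n\log n)}$. Assume also $\|W\|\le3$.

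Now take arbitrary $m,h,u$ as in the statement. Move $m$ and $u$ to nearby net points. This changes $\phi_h(m)$ and $\ip u{x-m}$ by $o(1)$. Let $w=h+\beta Wm-\artanh m$, so that $|w|\le2n^{0.6}$. Let $v$ be a net point nearest to the direction of $w$. By \eqref{eq:product},
\[
\pi_0(x)e^{\frac\beta2\ip x{Wx}+\ip hx}=\pi_m(x)\exp\Big(\phi_h(m)+\ip wy+\frac\beta2\ip y{Wy}-\frac{n\beta^2}4\bd^{\,2}\Big).
\]
On $B$ we have $|\ip wy|=O(n^{0.7})$ and $|y|^4/n=n\bd^{\,2}+O(n^{0.6})$. Hence $\log Z_h(B)\ge\phi_h(m)+\log Y-O(n^{0.7})$. The set $B$ is contained in the set in the statement, which completes the proof.
\end{proof}

\end{document}
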